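\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Global weak solutions for compressible viscoelastic fluid flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Compressible viscoelastic flows, entropy dissipation, weak
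solutions, anisotropic viscosity, Young measures}

\begin{abstract}
We prove that a class of three-dimensional compressible viscoelastic
systems without stress diffusion has global weak solutions for all periodic
data of finite energy. The class contains a corotational form of Yong's
revised Maxwell law and the Giesekus and FENE-P models, with a solvent
viscosity and a relaxation rate growing linearly with the density. The
solvent viscosity may be any constant strongly elliptic tensor. The pressure
is comparable to $\rho^\gamma$ at infinity, with $\gamma\ge 9/5$, and need
not be monotone. In the Newtonian case this removes, for constant
viscosities, the smallness of the anisotropy required by Bresch and Jabin.
\end{abstract}

\maketitle

\section{Introduction}

A polymer solution resists deformation in two ways. The solvent produces a
stress proportional to the present velocity gradient, while the dissolved
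chains store energy and release it with a delay. Maxwell described the
second effect by a relaxation equation for the stress. For compressible
flows, Yong \cite{Y14} let the shear and bulk stresses relax separately. He
coupled them to the velocity so that the work they do is exactly the source
of a quadratic stored energy. The resulting entropy identity serves twice in
\cite{Y14}. It makes the system symmetrizable, and it drives the error
estimate by which smooth solutions are compared with Navier-Stokes flows.

Here we apply this structure to another question, the existence of weak
solutions for large data. We consider
\begin{equation}\label{11}
\begin{aligned}
\partial_t\rho+\dv(\rho v)&=0,\\
\partial_t(\rho v)+\dv(\rho v\otimes v)+\nabla p(\rho)
 &=\dv(\A\nabla v)+\dv\big(\rho S(\sigma)\big),\\
\partial_t\sigma+v\cdot\nabla\sigma&=M(\sigma)\nabla v+R(\rho,\sigma)
\end{aligned}
\end{equation}
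on the torus $\Omega=(\R/2\pi\mathbb Z)^3$. The unknowns are the density
$\rho$, the velocity $v$ and an internal variable $\sigma$, such as the
conformation tensor. The solvent stress is $\A\nabla v$, and
$\tau=\rho S(\sigma)$ is the elastic stress. There is no diffusion in the
last equation.

Two open problems meet in \eqref{11}. The first is to extend to compressible
fluids the existence theory of Lions and Masmoudi \cite{LM} and Masmoudi
\cite{Mas} for incompressible viscoelastic flows. The second arises already
for $S=0$. It is to extend the theory of Lions \cite{L} and Feireisl,
Novotn\'y and Petzeltov\'a \cite{FNP} to a viscosity tensor that is far from
isotropic. The obstacle is the same in both. The classical proof of
compactness of the density rests on a pointwise relation between the
oscillations of $p$ and those of $\dv v$. A tensorial elastic stress or an
anisotropic viscosity makes this relation nonlocal, and its sign is lost.

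We will show that \eqref{11} has global weak solutions for all data of finite
energy, under the assumptions of Section 2. The idea is to treat the pressure
as one more Maxwell stress, and to work with the total stress
$\Sigma=\tau-pI$ and the total entropy. Formally, inertia plays no part at
high frequencies, so that $\dv(\A\nabla v+\Sigma)\approx0$ there. The
oscillations of $\Sigma$ and $\nabla v$ are therefore negatively correlated,
whatever $\A$ is. By the entropy identity, this correlation is the leading
source of the entropy carried by the oscillations. Thus the entropy again
serves twice, first for the bounds and then for stability.

The difficulty in making this rigorous is that $p$ is not known to be square
integrable, so that $\Sigma:\nabla v$ is not known to be integrable. We prove
that the \emph{variance} of the pressure with respect to the Young measure is
integrable nevertheless. This leads to a pointwise covariance inequality
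(Lemma \ref{key}). We then use the entropy only for extreme states, and an
ordinary variance for the others. For this reason no convexity or
monotonicity is needed.

Let us state the limits of the result. The solvent viscosity must be
positive. The relaxation rate must grow at least linearly with $\rho$, which
keeps the polymer viscosity bounded; a constant relaxation time is not
covered. Neither is the upper-convected Oldroyd-B model, for which the energy
does not bound the stress in $L^2$.

We now turn to earlier work. For compressible viscoelastic fluids, the
large-data weak solutions that we know of require diffusion in the
constitutive equation \cite{BS,BLS,BFM}, or a stress reduced to a scalar
\cite{LP}. A Galilei invariant version of Yong's model is studied in
\cite{Fr}, and a recent result on the compressible upper-convected Maxwell
model in analytic spaces is \cite{GH}. For $S=0$, Feireisl \cite{F02} allowed
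a pressure that is monotone outside a compact set. Bresch and Jabin \cite{BJ}
proved two further theorems. One allows a non-monotone pressure, with
isotropic viscosity, $\gamma>9/5$ and a growth condition on $p'$. The other
allows a small anisotropy, with a monotone pressure and $\gamma$ above a
threshold larger than $3$. Bresch and Burtea \cite{BB} treated general
anisotropy for the quasi-stationary Stokes system, in which inertia is absent.

Several ingredients below come from these and related works. Bresch and
Burtea used the energy balance in place of the effective flux to control
oscillations, and they also damped the continuity equation in their
approximation. The test functions and the commutator argument of Section 4
are those of Lions \cite{L}. Lemma \ref{varp} is modelled on Feireisl's bound
for the oscillation defect measure \cite{F01}. Renormalized transport of
defect measures is the method of \cite{LM,Mas}, and evolution equations for
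the Young measure of the density appear in \cite{PS}.

Section 2 contains the assumptions, the entropy identity and the examples. In
Section 3 we state the existence theorem and reduce it to a compactness
property. That property is proved in Sections 4 and 5.

\section{Entropy dissipation structure}

We write $(\nabla v)_{ij}=\partial_jv_i$, and $c,C$ denote positive constants.
Our assumptions are the following.

\medskip\noindent
(A1) $\A$ is a constant linear map on $\R^{3\times3}$, and for some $\mu>0$
\[
\A(a\otimes\xi):(a\otimes\xi)\ge\mu|a|^2|\xi|^2,\qquad a,\xi\in\R^3 .
\]
Hence $\int_\Omega\A\nabla v:\nabla v\ge\mu\int_\Omega|\nabla v|^2$, by
Plancherel's theorem.

\medskip\noindent
(A2) $p$ is locally Lipschitz on $[0,\infty)$, $p(0)=0$, and
\[
c\rho^\gamma-C\le p(\rho)\le C(\rho^\gamma+1)\quad\text{with }\gamma\ge9/5 .
\]

\noindent
(A3) $\sigma$ ranges over an open convex set $\cO\subset\R^N$, and $M,S,R$
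are smooth for $\rho>0$, $\sigma\in\cO$. There is a smooth $\psi\ge0$ on
$\cO$, with compact sublevel sets, such that
\begin{gather}
\psi'(\sigma)\cdot M(\sigma)U=S(\sigma):U\quad\text{for all }U\in\R^{3\times3},
\label{21}\\
d:=-\psi'\cdot R\ge c\rho|S|^2,\qquad |S|^2\le C(1+\psi+d).\label{22}
\end{gather}
The Newtonian case, with no $\sigma$ and $\psi=S=d=0$, is allowed.

\medskip
Condition \eqref{21} is the counterpart of the symmetry relation (2.3) in
\cite{Y14}, and \eqref{22} is a dissipation condition in the spirit of
\cite{Y04}. In the three examples below, $k=k(\rho)$ is smooth and
$c(1+\rho)\le k\le C(1+\rho)$.

\smallskip\noindent
\emph{The revised Maxwell law in corotational form.} Let
$\sigma=(\sigma_1,\sigma_2)$, with $\sigma_1$ symmetric and traceless and
$\sigma_2$ scalar. Let $\omega=(\nabla v-\nabla v^T)/2$, and let a dot stand
for $\partial_t+v\cdot\nabla$. The law is
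\begin{equation}\label{23}
\begin{aligned}
\dot\sigma_1&=\omega\sigma_1-\sigma_1\omega
+\frac1{\epsilon_1}\Big[\nabla v+\nabla v^T-\frac23\dv v\,I\Big]
-\frac{k\sigma_1}{\nu\epsilon_1^2},\\
\dot\sigma_2&=\frac1{\epsilon_2}\dv v-\frac{k\sigma_2}{\kappa\epsilon_2^2},
\qquad S=\frac{\sigma_1}{\epsilon_1}+\frac{\sigma_2}{\epsilon_2}I ,
\end{aligned}
\end{equation}
with positive constants $\epsilon_1,\epsilon_2,\nu,\kappa$. Take
$\psi=\frac14|\sigma_1|^2+\frac12\sigma_2^2$. Then $d\ge ck|S|^2$ and
$|S|^2\le C\psi$. Thus $k=\rho$ is admissible here as well.

\smallskip\noindent
\emph{The Giesekus model.} Here $\sigma=B$ is symmetric positive definite,
$0<\alpha\le1$, and
\begin{equation}\label{24}
\dot B=\nabla v\,B+B\nabla v^T-k\big[(B-I)+\alpha(B-I)^2\big],\qquad S=B-I .
\end{equation}
With $2\psi=\tr B-\log\det B-3$ we get
$2d=k\tr\big(S^2((1-\alpha)B^{-1}+\alpha I)\big)\ge\alpha k|S|^2$.

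\smallskip\noindent
\emph{The FENE-P model.} Here in addition $\tr B<\ell$, and
\begin{equation}\label{25}
\dot B=\nabla v\,B+B\nabla v^T-kS,\qquad S=\frac{B}{1-\tr B/\ell}-I .
\end{equation}
With $2\psi=-\ell\log(1-\tr B/\ell)-\log\det B+C$ we get
$2d=k\tr(S^2B^{-1})\ge k|S|^2/\ell$.

\medskip
Set $z=(\rho,\sigma)\in Z:=(0,\infty)\times\cO$ and
\[
\Phi(\rho)=\rho\int_1^\rho\frac{p(s)}{s^2}\,ds,\qquad
\eta(z)=\Phi(\rho)+\rho\psi(\sigma).
\]
Then $\Phi(0+)=0$ and $\rho\Phi'-\Phi=p$. There are $C_0>0$ and $\rho_*\ge1$
such that
\[
c\rho^\gamma\le\Phi+C_0\le C(1+\rho^\gamma),\qquad
\Phi'(\rho)\ge c\rho^{\gamma-1}\quad\text{for }\rho\ge\rho_* .
\]

To construct solutions we let the pressure relax too. Put
$\pi(\rho)=(\rho-\rho_*)_+^\gamma$. For $\epsilon,\delta\in[0,1]$, replace the
first two equations of \eqref{11} by
\begin{align}
\partial_t\rho+\dv(\rho v)&=-\delta\rho\pi,\label{26}\\
\partial_t(\rho v)+\dv(\rho v\otimes v)+\delta\rho\pi v+\epsilon\Delta^4v
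&=\dv(\A\nabla v+\Sigma).\label{27}
\end{align}
For $b\in C^1(Z)$ define a matrix $\cS[b]$ and a scalar $\cR[b]$ by
\[
\cS[b]:U=(b-\rho b_\rho)\tr U+b_\sigma\cdot M(\sigma)U,\qquad
\cR[b]=b_\sigma\cdot R-\delta\rho\pi b_\rho .
\]
Smooth solutions then satisfy
\begin{equation}\label{28}
\partial_tb(z)+\dv\big(b(z)v\big)=\cS[b]:\nabla v+\cR[b].
\end{equation}
By \eqref{21}, the choice $b=\eta$ gives
\begin{equation}\label{29}
\cS[\eta]=\Sigma,\qquad
-\cR[\eta]=Q:=\rho d+\delta\rho\pi(\Phi'+\psi)\ge0 .
\end{equation}
By \eqref{22},
\begin{equation}\label{210}
|\tau|^2+\delta\rho\pi\le CQ,\qquad \delta\rho^{2\gamma}\le C(1+Q),\qquad
\rho|S|^2\le C(\rho+\rho\psi+Q).
\end{equation}
Let $E(t)=\int_\Omega(\frac12\rho|v|^2+\eta)\,dx$. Multiplying \eqref{27} by
$v$ and using \eqref{29}, we find that smooth solutions satisfy, with equality,
\begin{equation}\label{211}
E(t)+\int_0^t\!\!\int_\Omega\Big(\A\nabla v:\nabla v+\epsilon|\Delta^2v|^2+Q
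+\frac\delta2\rho\pi|v|^2\Big)\le E_0:=E(0).
\end{equation}

Finally, fix $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on
$[-1,1]$. The functions $\chi_i=\zeta(i^{-1}\log\rho)\,\zeta(\psi/i)$,
$i\ge1$, belong to $C_c^\infty(Z)$. By \eqref{21},
\begin{equation}\label{212}
\begin{aligned}
|\cS[\chi_ib]-\chi_i\cS[b]|&\le Ci^{-1}|b|\big(1+|S|\one_{i\le\psi\le2i}\big),\\
|\cR[\chi_ib]-\chi_i\cR[b]|&\le Ci^{-1}|b|\big(\delta\pi+d\,\one_{i\le\psi\le2i}\big).
\end{aligned}
\end{equation}

\section{Existence theorem}

The variable $\sigma$ has no meaning in the vacuum. We therefore let $z$ take
values in the one-point compactification $\hat Z=Z\cup\{o\}$, with $z=o$ where
$\rho=0$. Functions on $Z$ such as $\rho,p,\tau,\eta,Q$, and all compactly
supported functions, are given the value $0$ at $o$. Constants keep their value.

Fix $T>0$ and write $\Omega_T=(0,T)\times\Omega$, $\iint=\int_{\Omega_T}$ and
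$L^qX=L^q(0,T;X(\Omega))$. The initial data are measurable maps
$z_0:\Omega\to\hat Z$ and $v_0:\Omega\to\R^3$ with
\begin{equation}\label{31}
\int_\Omega\rho_0>0,\qquad
E_0=\int_\Omega\Big(\frac12\rho_0|v_0|^2+\eta(z_0)\Big)<\infty .
\end{equation}

\begin{defn}
An \emph{$(\epsilon,\delta)$-solution} is a measurable pair $(z,v)$, with
$\rho\in L^2(\Omega_T)$ and $v\in L^2H^1$ ($v\in L^2H^4$ if $\epsilon>0$),
which has the following properties. Inequality \eqref{211} holds for almost
every $t$. Equations \eqref{26} and \eqref{27}, and \eqref{28} for every
$b\in C_c^1(Z)$, hold in distributions with the initial values $\rho_0$,
$\rho_0v_0$ and $b(z_0)$. A \emph{weak solution} of \eqref{11} is a
$(0,0)$-solution.
\end{defn}

\begin{thm}\label{main}
Assume {\rm(A1)--(A3)}. For every $T>0$ and all data satisfying \eqref{31},
system \eqref{11} has a weak solution on $\Omega_T$. Moreover,
$\rho\in L^{\gamma+1/5}(\Omega_T)$ and $\tau\in L^2(\Omega_T)$.
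\end{thm}

\begin{cor}\label{cor}
Assume {\rm(A1)} and {\rm(A2)}.

{\rm(i)} Each of the models \eqref{23}, \eqref{24}, \eqref{25} has a weak
solution for all data satisfying \eqref{31}. The constitutive law also holds
in distributions in the form
\[
\partial_t(\rho\sigma)+\dv(\rho\sigma v)=\rho M(\sigma)\nabla v+\rho R .
\]

{\rm(ii)} The barotropic Navier-Stokes equations with viscous stress
$\A\nabla v$ have a weak solution for all such data. In particular this holds
for the viscous force
$\mu_1(\partial_1^2+\partial_2^2)v+\mu_2\partial_3^2v+\mu_3\nabla\dv v$, with
arbitrary $\mu_1,\mu_2>0$ and $\mu_3\ge0$.
\end{cor}

The corollary uses a remark that will be needed again.

\begin{lem}\label{ext}
Let $(z,v)$ be an $(\epsilon,\delta)$-solution, and let $b\in C^1(Z)$ satisfy
$|b|\le C\rho(1+\psi)$. If $b(z),\cS[b](z)\in L^2(\Omega_T)$ and
$\cR[b](z),\delta\pi b(z)\in L^1(\Omega_T)$, then \eqref{28} holds for $b$.
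\end{lem}

\begin{proof}
Apply \eqref{28} to $\chi_ib$. The two errors in \eqref{212} are at most
$C(|b|/i+|\tau|\one_{\psi\ge i})$ and $C(\delta\pi|b|/i+Q\one_{\psi\ge i})$.
They tend to zero in $L^2$ and in $L^1$, respectively.
\end{proof}

In the three examples we have $|\sigma|\le C(1+\psi)$,
$|\sigma|+|M|\le C(1+|S|)$ and $|R|\le C(k+d)$. So the lemma applies to
$b=\rho\sigma$, and Corollary \ref{cor} follows from Theorem \ref{main}.

We now reduce the theorem to a compactness statement. By \eqref{210} and
\eqref{211}, the following norms are bounded in terms of $E_0$ and $T$:
\begin{equation}\label{32}
\begin{gathered}
\rho\in L^\infty L^\gamma,\qquad \rho|v|^2,\ \rho\psi\in L^\infty L^1,\qquad
\nabla v,\ \tau\in L^2(\Omega_T),\\
Q,\ \rho|S|^2,\ \delta\rho^{2\gamma},\ \delta\rho\pi|v|^2\in L^1(\Omega_T).
\end{gathered}
\end{equation}
Put $r=2\gamma/(\gamma+1)\ge9/7$. Then $\rho v$ is bounded in $L^\infty L^r$, and
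\begin{equation}\label{33}
\|\delta\rho\pi\|_{L^r(\Omega_T)}
+\|\delta\rho\pi v\|^2_{L^{2r/(r+1)}(\Omega_T)}\le C\delta^{1-1/r}.
\end{equation}
Hence there is $\delta_0>0$, depending only on $T$, an upper bound for $E_0$
and a lower bound for $\int\rho_0$, such that
$\int\rho(t)\ge\frac12\int\rho_0$ when $\delta\le\delta_0$. We assume
$\delta\le\delta_0$ from now on. The mean of $v$ is then controlled by
\eqref{32}, so $v$ is bounded in $L^2H^1\subset L^2L^6$. Consequently
$\rho v\otimes v$ is bounded in $L^2L^{18/17}$.

\begin{lem}\label{approx}
If $\epsilon,\delta>0$ and the data are smooth, with $z_0(\Omega)\subset Z$,
then an $(\epsilon,\delta)$-solution exists.
\end{lem}

\begin{proof}
Let $\Pi_K$ be the projection onto trigonometric polynomials of degree at most
$K$. For given $v\in L^2W^{2,\infty}$, solve
\[
\dot\rho=-\rho\dv v-\delta\rho\pi,\qquad \dot\sigma=M(\sigma)\nabla v+R
\]
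along the characteristics. The first equation bounds $\rho$ above and away from
zero. Moreover
$\dot\psi=S:\nabla v-d\le C|\nabla v|^2/\rho$. Thus $z$ stays in a compact
subset of $Z$. By Gronwall's inequality it is Lipschitz in $x$ and H\"older
continuous in $t$, with bounds depending only on the data and
$\|v\|_{L^2W^{2,\infty}}$. Couple this with
\[
\Pi_K\big(\rho\dot v+\epsilon\Delta^4v-\dv(\A\nabla v+\Sigma)\big)=0,\qquad
v=\Pi_Kv,\qquad v(0)=\Pi_Kv_0 .
\]
The contraction principle gives a local solution $(z_K,v_K)$, which satisfies
\eqref{211} with equality. Hence $v_K$ is bounded in
$L^2H^4\subset L^2W^{2,\infty}$, and then in $L^\infty L^2$, independently of
$K$. The solution therefore extends to $[0,T]$. Along a subsequence, $z_K$
converges uniformly and $v_K$ weakly in $L^2H^4$. By the Aubin-Lions lemma,
$\Pi_K(\rho_Kv_K)$, and hence $\rho_Kv_K$, converges in $L^2H^{-1}$. This
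suffices to pass to the limit in all the equations, and \eqref{211} follows by
lower semicontinuity.
\end{proof}

\begin{lem}\label{pressure}
For $(0,\delta)$-solutions with $0<\delta\le\delta_0$, the density is bounded in
$L^{\gamma+1/5}(\Omega_T)$ independently of $\delta$.
\end{lem}

\begin{proof}
Let $b=(1+\rho)^{1/5}-1$ and $q=5\gamma$. Then $b$ and $\rho b'$ are bounded in
$L^\infty L^q$, and $1/\gamma+1/q\le2/3$. Let $\Lambda=\nabla\Delta^{-1}$, with
$\Lambda1=0$. The field $w=\Lambda b$ is bounded in
$L^\infty W^{1,q}\subset L^\infty(\Omega_T)$. By Lemma \ref{ext},
\[
\partial_tw=-\Lambda\dv(bv)+\Lambda\big((b-\rho b')\dv v\big)
-\Lambda(\delta\rho\pi b').
\]
Test \eqref{27} with $\varphi(t)w$, where $\varphi\in C_c^\infty(0,T)$,
$0\le\varphi\le1$ and $\int|\varphi'|\le2$. Since $p\in L^2$ for $\delta>0$,
this is justified by mollification and the bounds that follow.

The field $v\cdot\nabla w$ and the first two terms of $\partial_tw$ are bounded
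in $L^2L^s$ with $1/s=1/q+1/6$. They pair with $\rho v$, since
$1/\gamma+1/6+1/s\le1$. Next, $\delta\rho\pi b'\le C\delta\rho^{\gamma+1/5}$ is
bounded in $L^{s_1}(\Omega_T)$ with $1/s_1=1/2+1/(2q)$. Its image under
$\Lambda$ pairs with $\rho v\in L^\infty L^r$, since
\[
\frac1r+\frac1{s_1}-\frac13=\frac23+\frac12\Big(\frac1\gamma+\frac1q\Big)\le1 .
\]
The terms containing $\varphi'$, $\delta\rho\pi v$, $\A\nabla v$, $\tau$ and
the mean of $b$ are bounded by \eqref{32} and \eqref{33}. Hence
$\iint\varphi\,p\,b\le C$, and (A2) gives the claim.
\end{proof}

Consider now $(\epsilon_n,\delta_n)$-solutions $(z_n,v_n)$ whose data satisfy
\begin{equation}\label{34}
z_{0,n}\to z_0\ \text{a.e. in }\hat Z,\qquad
\rho_{0,n}v_{0,n}\to\rho_0v_0\ \text{in }L^1,\qquad E_{0,n}\to E_0 ,
\end{equation}
in one of the two cases
\[
\text{(I)}\quad\delta_n=\delta>0,\ \ \epsilon_n\to0;\qquad\qquad
\text{(II)}\quad\epsilon_n=0,\ \ 0<\delta_n\to\delta=0 .
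\]
In both cases $\rho_n$ is bounded in $L^{\gamma+1/5}\subset L^2$, by \eqref{32}
or by Lemma \ref{pressure}. So $\Sigma_n=\Sigma(z_n)$ is bounded in
$L^s(\Omega_T)$ for some $s>1$. The time derivatives of $\rho_n$, $\rho_nv_n$
and $b(z_n)$, $b\in C_c^1(Z)$, are bounded in $L^sH^{-4}$ for some $s>1$. Also,
$L^r$ is compactly embedded in $H^{-1}$. Along a subsequence we thus have
\begin{equation}\label{35}
v_n\rightharpoonup v\ \text{in }L^2H^1,\qquad
\rho_n,\ \rho_nv_n,\ b(z_n)\ \text{converge in }C([0,T];H^{-1}).
\end{equation}
In particular, the product of any of these three sequences with $v_n$ converges
in distributions to the product of the limits.

We also have
\begin{equation}\label{36}
\lim_{i\to\infty}\sup_n\big\|\big((1-\chi_i)f\big)(z_n)\big\|_{L^1(\Omega_T)}=0
\qquad\text{for }f=\rho,\ p,\ \tau .
\end{equation}
Indeed, fix $L>1$. Where $\rho_n<1/L$ we have
$|f|\le C/L+(\rho_n|S(\sigma_n)|^2/L)^{1/2}$. For $i>\log L$, the rest of the
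set $\{\chi_i(z_n)\ne1\}$ has measure at most $C/L+CL/i$, and $f(z_n)$ is
equi-integrable.

\begin{prop}\label{compact}
In both cases a subsequence of $z_n$ converges in $\hat Z$ almost everywhere.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{compact}]
Let $z$ be the limit. By \eqref{36}, the sequences $\rho_n$ and $\Sigma_n$
converge in $L^1$ to $\rho$ and $\Sigma(z)$. Together with \eqref{35}, this
allows us to pass to the limit in \eqref{26}, \eqref{27} and \eqref{28}. Only
the damping term in \eqref{27} needs comment. In case (II) it vanishes by
\eqref{33}. In case (I), $(\rho_n\pi(\rho_n))^{1/2}$ converges strongly in
$L^2$, and its product with $v_n$ converges weakly in $L^2$. Inequality
\eqref{211} is preserved by Fatou's lemma and weak lower semicontinuity. So
$(z,v)$ is a $(0,\delta)$-solution.

It remains to approximate the data. Fix $\sigma_*\in\cO$. Truncate $\rho_0$ at
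the levels $1/n$ and $n$. Replace $\sigma_0$ by $\sigma_*$ where $\rho_0=0$ or
$\psi(\sigma_0)>n$, and $v_0$ by $0$ where $\rho_0=0$ or $|v_0|^2>n$. Then
mollify at a sufficiently small scale. Since $\cO$ is convex, we obtain smooth
data with values in $Z$. A subsequence satisfies \eqref{34}, by dominated
convergence. Lemma \ref{approx} and case (I) now give a $(0,\delta)$-solution
with the data $(z_0,v_0)$ for each small $\delta>0$. Case (II) then gives the
weak solution.
\end{proof}

\section{Flux estimate}

In this section and the next we prove Proposition \ref{compact}. We begin with
some analytic tools. A sequence of matrix Fourier multipliers is said to have
\emph{order $-m$} if the symbols $K_n$ vanish at $\xi=0$, converge pointwise on
$\mathbb Z^3$, and satisfy
$|\partial^\alpha K_n(\xi)|\le C_\alpha|\xi|^{-m-|\alpha|}$ for all $\alpha$ and
all real $\xi$ with $|\xi|\ge1/2$. By the Marcinkiewicz theorem, a sequence of
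order $0$ is uniformly bounded on $L^q(\Omega)$ for $1<q<\infty$.

\begin{lem}\label{tools}
{\rm(i)} Let $\cK_n$ have order $0$. Let $G_n$ be bounded in
$L^\infty(\Omega_T)$ and tend to zero in $L^\infty H^{-1}$, and let $a_n$ be
bounded in $L^2H^1$. Then $[a_n,\cK_n]G_n\to0$ in $L^2L^s$ for every $s<6$. If
$a_n$ is a fixed smooth function, the convergence holds in $L^q(\Omega_T)$ for
every $q<\infty$.

{\rm(ii)} Let $v\in L^2H^1$. Let a vector $f\in L^\infty(\Omega_T)$ solve
$\partial_tf+\dv(fv)=h\in L^1(\Omega_T)$ with initial value $f_0$, and put
$Df=h-f\dv v$. Then, for every $C^1$ function $F$,
\[
\partial_tF(f)+\dv(F(f)v)=F'(f)Df+F(f)\dv v ,
\]
with initial value $F(f_0)$.
\end{lem}

\begin{proof}
Part (ii) is the renormalization theorem of DiPerna and Lions \cite{DL}. For
(i), fix $1<s<s_1<6$. The remainder $a_n-\Pi_Ka_n$ is small in $L^2L^{s_1}$ for
large $K$, uniformly in $n$. So its commutator is small in $L^2L^s$. For a
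single mode $e^{ij\cdot x}$ we have
$|K_n(\xi+j)-K_n(\xi)|\le C_j(1+|\xi|)^{-1}$, whence
\[
\|[e^{ij\cdot x},\cK_n]G_n\|_{L^2(\Omega)}\le C_j\|G_n\|_{H^{-1}(\Omega)}\to0
\]
uniformly in $t$. These commutators are bounded in every $L^\infty L^q$, and
interpolation gives both claims.
\end{proof}

Along a subsequence, $(z_n,\nabla v_n)$ generates a Young measure $P_{t,x}$ on
$\hat Z\times\R^{3\times3}$. We call its variables $(z,U)$ and write
$\av{\cdot}$ for its mean. Thus $F(z_n,\nabla v_n)\rightharpoonup\av F$ for
continuous $F$ with $|F|\le C(1+|U|)$, and $\av U=\nabla v$. By \eqref{36}, weak
limits are given in the same way for Lipschitz functions of $\rho,p,\tau$ and
$b\in C_c(Z)$, and for $p\,b$. By lower semicontinuity,
\begin{equation}\label{41}
\av{|U|^2+|\tau|^2+\rho^2+\rho^\gamma+\rho\psi+Q}\in L^1(\Omega_T).
\end{equation}
Here and below, $Q$ and $\cR$ are formed with the limit $\delta$. We set
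\[
\cov(f,g)=\av{(f-\av f):(g-\av g)},\qquad \var f=\cov(f,f).
\]
Note that $2\var f$ is the mean of $|f(z)-f(z')|^2$ over two independent copies
$z,z'$. By \eqref{28} and \eqref{35}, for $b\in C_c^1(Z)$,
\begin{equation}\label{42}
\partial_t\av b+\dv(\av bv)=\av{\cS[b]:U+\cR[b]},\qquad \av b|_{t=0}=b(z_0).
\end{equation}

The next lemma says that inertia does not see the oscillations of $z_n$.

\begin{lem}\label{flux}
Let $\cT_n$ have order $-1$, let $\varphi\in C_c^\infty((0,T)\times\Omega)$,
and let $b\in C_c^\infty(Z)$ be scalar or matrix valued. Put
\[
G_n=\varphi\big(b(z_n)-\av b\big),\qquad w_n=\cT_nG_n\in\R^3 ,
\]
and suppose that $w_n\in L^2H^4$ if $\epsilon_n>0$. Then
\[
\iint\big(\A\nabla v_n:\nabla w_n+\epsilon_n\Delta^2v_n\cdot\Delta^2w_n
+\Sigma_n:\nabla w_n\big)\to0 .
\]
\end{lem}

\begin{proof}
By \eqref{35}, $G_n\to0$ in $L^\infty H^{-1}$. So $w_n\to0$ in $L^\infty L^2$.
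Since $w_n$ is bounded in $L^\infty W^{1,q}$ for all $q<\infty$, it tends to
zero uniformly. Subtracting \eqref{42} from \eqref{28}, we get
\[
\partial_tG_n+\dv(G_nv_n)+\dv\big(\varphi\av b(v_n-v)\big)=H_n .
\]
Here, if $h_n$ and $h$ denote the right-hand sides of \eqref{28} and \eqref{42},
\[
H_n=\varphi(h_n-h)+(\partial_t\varphi+v_n\cdot\nabla\varphi)(b(z_n)-\av b)
+\av b(v_n-v)\cdot\nabla\varphi ,
\]
and $H_n\rightharpoonup0$ in $L^2(\Omega_T)$. With
$\cK_n^j=\partial_j\cT_n$ and summation over $j$, it follows that
\begin{equation}\label{43}
\partial_tw_n+v_n\cdot\nabla w_n=[v_n^j,\cK_n^j]G_n+\cT_nH_n
-\cK_n^j\big(\varphi\av b(v_n^j-v^j)\big).
\end{equation}
In particular $\partial_tw_n\in L^2L^6$, and $w_n$ is an admissible test
function in \eqref{27}. The damping term tends to zero by \eqref{33}. It
remains to show that the integral of $\rho_nv_n$ against each term of
\eqref{43} tends to zero.

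For the first term we use Lemma \ref{tools}(i), since $\rho_nv_n$ is bounded in
$L^\infty L^r$ and $r'<6$. For the second, $\cT_nH_n\rightharpoonup0$ in
$L^2H^1$, while $\rho_nv_n$ converges in $L^2H^{-1}$. For the third, note that
$(\cK_n^j)^*(\rho_nv_n)$ converges weakly in $L^r$ for each $t$, because it is
bounded there and its Fourier coefficients converge. Its product with the
bounded function $\varphi\av b$ then converges in $H^{-1}$ for almost every
$t$, and hence in $L^2H^{-1}$. This product is paired with $v_n^j-v^j$, which
tends to zero weakly in $L^2H^1$.
\end{proof}

\begin{lem}\label{varp}
The variance $\var p$ belongs to $L^1(\Omega_T)$.
\end{lem}

\begin{proof}
In case (I) the pressures are bounded in $L^2$, and the claim is immediate. In
case (II), apply Lemma \ref{flux} with $\cT_n=\nabla\Delta^{-1}$, a scalar $b$
and $\varphi=\varphi(t)\in[0,1]$. Then $\dv w_n$ equals $G_n$ minus its mean,
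and the mean tends to zero uniformly. Therefore
\[
\iint\varphi\cov(p,b)=\lim\iint(\A\nabla v_n+\tau_n):\nabla w_n
\le C\Big(\iint\var b\Big)^{1/2},
\]
with $C$ independent of $b$ and $\varphi$. Let $\varphi\to1$, and let $b$ tend
boundedly and pointwise to $p_k=\max\{-k,\min\{p,k\}\}$. The truncation is
nondecreasing and $1$-Lipschitz, so $\cov(p,p_k)\ge\var p_k$. Hence
$\iint\var p_k\le C^2$. Now let $k\to\infty$ and use monotone convergence.
\end{proof}

By \eqref{41} and Lemma \ref{varp}, $\var\Sigma$ is integrable. The following
inequality takes the place of the effective viscous flux identity.

\begin{lem}\label{key}
For almost every $(t,x)$, and every Borel function
$g:\hat Z\to\R^{3\times3}$ with $\av{|g|^2}<\infty$,
\begin{equation}\label{44}
\cov(g,U)\le\frac1{4\mu}\var(\Sigma-g).
\end{equation}
\end{lem}

\begin{proof}
For a matrix field $G$, let $w=\cT_nG$ be the solution with mean zero of
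\[
\int_\Omega\big(\A\nabla u:\nabla w+\epsilon_n\Delta^2u\cdot\Delta^2w\big)
=\int_\Omega G:\nabla u\qquad\text{for all smooth }u .
\]
The symbol on the left has symmetric part at least
$\mu|\xi|^2+\epsilon_n|\xi|^8$. So $\cT_n$ has order $-1$, and it maps $L^2$
into $H^4$ when $\epsilon_n>0$. The sequence $\cK_n=\nabla\cT_n$ has order $0$.
Taking $u=w$ gives
\begin{equation}\label{45}
\int_\Omega G:\cK_nG\ge\mu\int_\Omega|\cK_nG|^2 .
\end{equation}

First let $g\in C_c^\infty(Z)$, and put $g_n=g(z_n)-\av g$ and
$W_n=\cK_ng_n$. Then $W_n\rightharpoonup0$ in $L^q(\Omega_T)$ for every
$q<\infty$. By Lemma \ref{tools}(i), smooth factors commute with $\cK_n$ on
$g_n$, up to errors that vanish in all these spaces. Lemma \ref{flux}, applied
with $\varphi^2$, gives
\begin{equation}\label{46}
\iint\varphi^2\cov(g,U)=\lim\iint\varphi^2g_n:\nabla v_n
=-\lim\iint\varphi^2\Sigma_n:W_n .
\end{equation}
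Inequality \eqref{45}, applied to $G=\varphi g_n$, gives
\begin{equation}\label{47}
\iint\varphi^2g(z_n):W_n\ge\mu\iint\varphi^2|W_n|^2+o(1).
\end{equation}
Let $Y=\Sigma-g$, and let $Y^k$ be its projection onto the ball of radius $k$.
As $k\to\infty$, $Y(z_n)-Y^k(z_n)$ tends to zero in $L^s$ for some $s>1$,
uniformly in $n$. Its contribution against $W_n$ is therefore negligible. Since
$W_n\rightharpoonup0$, we may subtract $\av{Y^k}$ from $Y^k(z_n)$. Young's
inequality then gives
\[
-\iint\varphi^2Y^k(z_n):W_n\le\mu\iint\varphi^2|W_n|^2
+\frac1{4\mu}\iint\varphi^2\var Y^k+o(1).
\]
Moreover $\var Y^k\le\var Y$. Combining this with \eqref{46} and \eqref{47}, we
obtain \eqref{44} integrated against $\varphi^2$, and hence almost everywhere.

Choose one null set for a countable family of such $g$ that is uniformly dense
in $C_c(Z)$, and enlarge it so that $\av{|U|^2+|\Sigma|^2}<\infty$ elsewhere.
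Both sides of \eqref{44} are continuous in $g\in L^2(P_{t,x})$, and they do not
change when a constant is added to $g$. We may thus assume $g(o)=0$ and
conclude by density.
\end{proof}

\section{Defect estimate}

We now show that the $z$-marginal of $P_{t,x}$ is a Dirac mass almost
everywhere. This implies that $z_n$ converges in measure, and so proves
Proposition \ref{compact}. Define
\[
\cD[b]=\cov(\cS[b],U)+\av{\cS[b]-bI}:\nabla v+\av{\cR[b]} .
\]
This expression is linear in $b$ and vanishes on constants. By \eqref{42},
$D\av b=\cD[b]$ whenever $b$ is a constant plus an element of $C_c^1(Z)$.

\medskip\noindent
\emph{Step 1: a weight.} Fix $i$ and put $m=\av{\rho\chi_i}$. This function is
bounded, and $\partial_tm+\dv(mv)=h_i$ by \eqref{42}. Since $\cS[\rho]=0$ and
$\cR[\rho]\le0$, \eqref{212} and \eqref{210} give
$h_i\le Ci^{-1}\av{(\rho+|\tau|)|U|+Q}$. By \eqref{41},
\begin{equation}\label{51}
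\iint(h_i)_+\le C_1/i ,
\end{equation}
with $C_1$ independent of $i$. All other constants in this section may depend
on $i$.

Choose a compact neighborhood $K\subset Z$ of $\supp\chi_i$, and
$\chi\in C_c^\infty(Z)$ with $0\le\chi\le1$ and $\chi=1$ near $K$. Put
\[
\beta(z)=(\chi,\chi z),\qquad V=\var\beta .
\]
For $z\in\supp\chi_i$ and $z'\in\hat Z$ we have
\begin{equation}\label{52}
|\beta(z)-\beta(z')|\ge c\min\{1,|z-z'|\},
\end{equation}
where $|z-o|=\infty$. This is clear if $\chi(z')\le1/2$. Otherwise $z'$ is
recovered from $\beta(z')$ by a Lipschitz map. Thus $\one_{K^c}(z')$ and
$|g(z)-g(z')|^2$ are at most $C|\beta(z)-\beta(z')|^2$, for any fixed Lipschitz
function $g$ with compact support in $Z$. Multiply by $(\rho\chi_i)(z)$ and
average over $z$ and $z'$. We obtain
\begin{equation}\label{53}
m\av{\one_{K^c}}\le CV,\qquad m\var g\le CV .
\end{equation}
In the same way, $p(z')^2\le2|p(z')-p(z)|^2+C$ for $z\in\supp\chi_i$, so that
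\begin{equation}\label{54}
m\av{\rho^{2\gamma}}\le C(1+\var p)\in L^1(\Omega_T).
\end{equation}

\medskip\noindent
\emph{Step 2: a pointwise inequality.} Our measure of the defect is
\[
X=V+\av{b^*},\qquad b^*=(1-\chi)(\eta+C_0)\ge0 .
\]
Fix $(t,x)$, treat $\av\beta$ as a constant, and put
$b^0=|\beta-\av\beta|^2$. Then
$DV=\cD[|\beta|^2]-2\av\beta\cdot\cD[\beta]=\cD[b^0]$. We claim that, almost
everywhere,
\begin{equation}\label{55}
m\big(\cD[b^0]+\cD[b^*]\big)\le C(1+|\nabla v|^2)X .
\end{equation}

Consider first the covariance terms. By the entropy identity \eqref{29},
\[
\cS[b^0]+\cS[b^*]=\Sigma+C_0I+\cS[b^0]-g^*,\qquad g^*=\cS[\chi(\eta+C_0)] .
\]
The function $g^*$ is Lipschitz with compact support, and
$|\cS[b^0]|\le C|\beta-\av\beta|$. Lemma \ref{key} and \eqref{53} give
\begin{equation}\label{56}
m\cov\big(\cS[b^0]+\cS[b^*],U\big)\le\frac m{4\mu}\var\big(\cS[b^0]-g^*\big)\le CV .
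\end{equation}

Next, $b\mapsto\cS[b]-bI$ and $b\mapsto\cR[b]$ are derivations. Hence
\[
\av{\cS[b^0]-b^0I}=2\av{(\beta-\av\beta)\cdot(\cS[\beta]-\beta I)},\qquad
\av{\cR[b^0]}=2\av{(\beta-\av\beta)\cdot\cR[\beta]} .
\]
These are covariances of $\beta$ with Lipschitz functions of compact support.
By the Cauchy-Schwarz inequality and \eqref{53}, their contribution to
\eqref{55} is at most $C(1+|\nabla v|)V$.

Finally, $\cS[b^*]-b^*I$ and $\cR[b^*]$ vanish on $K$ and are bounded on
$\supp\chi$. Elsewhere they equal $\Sigma-\eta I$ and $-Q$. So, by \eqref{210},
\[
|\cS[b^*]-b^*I|\le C(1+b^*+|\tau|)\one_{K^c},\qquad
\cR[b^*]\le(C-c|\tau|^2)\one_{K^c}.
\]
Young's inequality absorbs the term $|\tau||\nabla v|$ and gives
\[
\av{\cS[b^*]-b^*I}:\nabla v+\av{\cR[b^*]}
\le C|\nabla v|\av{b^*}+C(1+|\nabla v|^2)\av{\one_{K^c}} .
\]
Together with \eqref{53} and \eqref{56}, this proves \eqref{55}.

\medskip\noindent
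\emph{Step 3: integration.} Since $b^*$ is unbounded, we approximate it. Put
\[
\eta_j=\zeta(j^{-2}\log\rho)\big[\Phi+\rho\psi\zeta(\psi/j)\big],\qquad
b_j=(1-\chi)(\eta_j+C_0)\ge0,
\]
and $X_j=V+\av{b_j}$. The function $b_j-C_0$ belongs to $C_c^1(Z)$, and
$b_j=b^*$ on any given compact subset of $Z$ for large $j$. With
$\theta(s)=s\zeta(s)$ we have
\[
\cS[\eta_j]=\zeta(j^{-2}\log\rho)\big[\theta'(\psi/j)\tau-pI\big]
-j^{-2}\zeta'(j^{-2}\log\rho)\big[\Phi+j\rho\,\theta(\psi/j)\big]I .
\]
Also, $|\partial_\rho\eta_j|\le C(\Phi'+\psi)$ for $\rho\ge\rho_*$. Therefore,
uniformly in $j$,
\[
b_j\le C(1+\rho^\gamma+\rho\psi),\qquad
|\cS[b_j]|\le C(1+\rho^\gamma+|\tau|),\qquad |\cR[b_j]|\le C(1+Q).
\]
By dominated convergence for $P_{t,x}$, we have $X_j\to X$ and
$\cD[b_j]\to\cD[b^*]$ almost everywhere. Moreover,
\begin{equation}\label{57}
m|DX_j|\le Cm\av{1+\rho^{2\gamma}+|\tau|^2+|U|^2+Q}+CX_j|\nabla v| .
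\end{equation}
The first term on the right is integrable, by \eqref{41} and \eqref{54}.

For $a,\lambda\in(0,1)$ let $\Theta(s)=1-(1+s/\lambda)^{-a}$. On $[0,\infty)$ we
have $0\le\Theta\le1$, $0\le\Theta'\le a/\lambda$ and $s\Theta'(s)\le a$. The
product $m\Theta(X_j)$ is a smooth function of finitely many bounded moments,
so Lemma \ref{tools}(ii) applies. Its initial value is zero. Indeed, $V=0$
initially, and where $m>0$ we have $z_0\in K$ and $b_j(z_0)=0$. Testing with
$T-t$, we get
\[
\iint m\Theta(X_j)=\iint(T-t)\big[h_i\Theta(X_j)+m\Theta'(X_j)DX_j\big].
\]
By \eqref{57} and the bounds on $\Theta'$, we may let $j\to\infty$. Then
\eqref{51} and \eqref{55} give
\[
\iint m\Theta(X)\le\frac{C_1T}i+Ca\iint(1+|\nabla v|^2).
\]
Let $\lambda\to0$ and then $a\to0$. The result is
\begin{equation}\label{58}
\iint m\,\one_{X>0}\le C_1T/i .
\end{equation}

Let $\mathcal N$ be the set of $(t,x)$ at which the $z$-marginal of $P_{t,x}$ is
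not a Dirac mass. It does not depend on $i$. By \eqref{52}, $V>0$ at every point
of $\mathcal N$ where $m>0$. So \eqref{58} yields
$\int_{\mathcal N}\av{\rho\chi_i}\le C_1T/i$. Letting $i\to\infty$, we find that
$\av\rho=0$ almost everywhere on $\mathcal N$. But $\av\rho=0$ means that the
marginal is the Dirac mass at $o$. Hence $\mathcal N$ is a null set, and
Proposition \ref{compact} and Theorem \ref{main} are proved. \qed

\end{document}
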